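\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=black]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{question}{Question}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\B}{\mathcal B}
\newcommand{\F}{\mathcal F}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Absolutely normal numbers with nearly optimal discrepancy in every base}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a set of Hausdorff dimension $1$ of real numbers $x$ such that, for every integer $b\geq2$, the first $N$ terms of the sequence $(b^nx \bmod 1)$ have discrepancy at most $(\log N)^{5/2+o(1)}/N$. The power of $N$ is best possible, by a theorem of Schmidt (1972). The best earlier bound valid in all bases was $O(N^{-1/2})$, due to Aistleitner, Becher, Scheerer and Slaman (2017).
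\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background}
For a real number $x$, an integer $b\geq2$ and $N\geq1$, the \emph{discrepancy} of $x$ in base $b$ is
\[
D_N(x,b):=\sup_{0\leq y<y'\leq1}\left|\frac{\#\{0\leq n<N:\{b^nx\}\in[y,y')\}}{N}-(y'-y)\right|.
\]
The number $x$ is \emph{normal} in base $b$ if $D_N(x,b)\to0$, and \emph{absolutely normal} if this holds for every $b$. Borel proved that almost every number is absolutely normal. For a typical $x$ the convergence is slow, since $D_N(x,b)$ obeys a law of the iterated logarithm at the scale $\sqrt{\log\log N/N}$ \cite{Philipp,Fukuyama}. On the other hand, Schmidt \cite{Schmidt} proved that every sequence has discrepancy at least $c\log N/N$ for infinitely many $N$, where $c>0$ is absolute.

Korobov \cite{Korobov} asked how quickly $D_N(x,b)$ can tend to zero. In a single base, Levin \cite{Levin99} came within a logarithm of Schmidt's bound by prescribing the digits of $x$ algebraically. Such a prescription gives no control of the digits in an independent base. For absolutely normal numbers even the correct power of $N$ has remained open, with possible exponents ranging from $1/2$ to $1$ \cite{ABSS}.

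In this paper we show that the correct exponent is $1$.

\subsection{Main results}

\begin{thm}\label{thm:main}
Let $\omega:\N\to[1,\infty)$ be non-decreasing and unbounded. There exist a Borel set $K\subset[0,1)$ with $\dim_HK=1$ and constants $C_2,C_3,\ldots$ such that
\begin{equation}\label{eq:main}
D_N(x,b)\leq C_b\,\omega(N)\,\frac{(\log N)^{5/2}}{N}
\qquad\text{for all }x\in K,\ b\geq2,\ N\geq2.
\end{equation}
If \eqref{eq:main} is required only for a given finite set of bases, the factor $\omega(N)$ may be omitted.
\end{thm}

In particular, there are numbers with $D_N(x,b)=O_{b,\varepsilon}(N^{-1+\varepsilon})$ for all $b$ and all $\varepsilon>0$. By Schmidt's theorem, this fails for every $x$ if $\varepsilon=0$. The size of $K$ is also optimal in terms of dimension, and the law of the iterated logarithm forces $K$ to be Lebesgue null. There are computable examples; see Remark~\ref{rem:computable}.

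We do not determine the best power of $\log N$. It is unknown even for one base, where it lies between $1$ and Levin's exponent $2$. This leaves the following question.

\begin{question}
Is there an $x$ with $D_N(x,b)=O_b((\log N)^2/N)$ for all $b\geq2$, or at least for $b=2$ and $b=3$?
\end{question}

\subsection{Prior results and general context}
For one base, Levin's bound $O((\log N)^2/N)$ comes from the Pascal triangle modulo $2$. Becher and Carton \cite{BC} recast his construction in terms of nested perfect necklaces, and Hofer and Larcher \cite{HL} proved that his estimate is sharp for his binary example. For all bases at once, Levin \cite{Levin79} obtained $O((\log N)^3/\sqrt N)$. The closest result to ours is that of Aistleitner, Becher, Scheerer and Slaman \cite{ABSS}, who constructed a number with $D_N(x,b)=O_b(N^{-1/2})$ for every $b$. To our knowledge no exponent above $1/2$ was previously available, even for two multiplicatively independent bases. See \cite{Bugeaud} for further history.

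Our proof shares some features with Algom's construction \cite{Algom} of $\times p$-invariant measures with no dimension dropping projections. Building on Grillenberger \cite{Grillenberger}, he draws each new library of words at random from the \emph{balanced} concatenations of the old ones. A concentration inequality then enforces a large family of constraints on all internal windows at once. Each stage is paid for with a small amount of dimension, a principle he attributes to Orponen and Rutar \cite{OR}. We follow this principle, with word frequencies in many bases as the constraints.

Exact balancing refers to one base, whereas we balance in conditional mean. The rule we use is modelled on the self-balancing walk of Alweiss, Liu and Sawhney \cite{ALS}. A related feedback rule for independent samples was used by Dwivedi, Feldheim, Gurel-Gurevich and Ramdas \cite{DFGR}. In \cite{ALS} the vectors are fixed in advance. Ours depend on all earlier choices, and what we use instead is that their covariance does not. We also borrow the factorization method of discrepancy theory \cite{MNT} and Gordin's martingale decomposition \cite{Gordin}.

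\subsection{Proof sketch}
Fix finitely many independent bases and a parameter $k$, which plays the role of $\log N$.

\medskip
\noindent\textbf{Step 1: orbits as vector sums.}
For each base we encode an orbit segment by a vector of weighted word counts. The weights are chosen so that every segment of length $O(k)$ has norm $O(k)$, while every interval is read off by a functional of norm $O(\sqrt k)$. Nearly periodic words can occur many times in a short segment, so they receive smaller weights.

\medskip
\noindent\textbf{Step 2: non-resonant windows.}
We choose the binary digits of $x$ in rounds of length $O(k)$. An elementary gap principle provides, in each round and for each base, a window of $k$ consecutive orbit points that is almost uncorrelated with the orbits in all the other bases.

\medskip
\noindent\textbf{Step 3: balancing and pruning.}
In each round we bias the new digits against the error accumulated so far, using these windows. The error vector in each base then satisfies a contracting linear recursion with martingale noise. With high probability it stays of size $O(k^2)$ in all the directions that matter, for $2^k$ rounds. We discard the remaining outcomes. The surviving intervals form a library on which the counting error is $O(k^{5/2})$.

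\medskip
\noindent\textbf{Step 4: iteration.}
The bias costs less than one bit per round, so the loss of dimension is at most $1/k$. We repeat the construction inside each surviving interval, doubling $k$ and slowly enlarging the set of bases.

\subsection{Organization}
Section~\ref{sec:prelim} fixes notation and two standard tools. Section~\ref{sec:main} states the finite-scale balancing theorem and derives Theorem~\ref{thm:main} from it. The balancing theorem is proved in Section~\ref{sec:balancing}.

\section{Preliminaries}\label{sec:prelim}

Dyadic and $b$-adic intervals are half-open, and functions on $[0,1)$ are extended periodically. For a finite set $\mathcal I$ of non-negative integers, put
\[
\Delta_b(x;\mathcal I):=\sup_{0\leq y<y'\leq1}\Bigl|\sum_{n\in\mathcal I}\bigl(1_{[y,y')}(\{b^nx\})-(y'-y)\bigr)\Bigr|.
\]
This is at most $|\mathcal I|$, is subadditive over disjoint unions, and equals $ND_N(x,b)$ for $\mathcal I=\{0,\ldots,N-1\}$. We write $\E_If$ for the Lebesgue average of $f$ over an interval $I$.

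\begin{lemma}\label{lem:periodic}
Let $q\in\N$, let $f$ be a bounded Borel function of period $1/q$, and let $|I|\geq1/q$. Then
\[
\Bigl|\E_If-\int_0^1f\Bigr|\leq\frac{2\|f\|_\infty}{q|I|},
\qquad\text{and}\qquad
\E_If\leq2\int_0^1f\quad\text{if }f\geq0.
\]
\end{lemma}

\begin{proof}
The interval $I$ consists of whole periods and a remainder shorter than one period. It is also covered by at most $2q|I|$ periods.
\end{proof}

\begin{thm}[Freedman \cite{Freedman}]\label{thm:freedman}
Let $Z_1,\ldots,Z_n$ be martingale differences with $|Z_i|\leq M$, whose conditional variances almost surely sum to at most $v$. Then, for $u>0$,
\[
\mathbb P\bigl(|Z_1+\cdots+Z_n|\geq u\bigr)\leq2\exp\Bigl(-\frac{u^2}{2v+2Mu/3}\Bigr).
\]
\end{thm}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

\subsection{The balancing theorem}
The following statement is the only input to this section.

\begin{thm}\label{thm:balancing}
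For every finite non-empty set $\B$ of integer bases there are constants $C(\B)$ and $k_0(\B)$ with the following property. For each integer $k\geq k_0(\B)$ there is $\delta\leq2^{-2^k}$ such that every dyadic interval $J\subset[0,1)$ admits a library $\mathcal W$ of dyadic subintervals of length $\delta|J|$, and a probability measure $\mu_J$ on $\bigcup\mathcal W$, satisfying:
\begin{enumerate}
\item[(a)] If $x\in\bigcup\mathcal W$, $b\in\B$, and $\mathcal I$ is a set of consecutive integers $n$ with $|J|^{-1}\leq b^n<(\delta|J|)^{-1}$, then
\[
\Delta_b(x;\mathcal I)\leq C(\B)\,k^{5/2}.
\]
\item[(b)] If $I\subset J$ is dyadic and $|I|\geq\delta|J|$, then
\[
\mu_J(I)\leq3\,(|I|/|J|)^{1-1/k}.
\]
\end{enumerate}
\end{thm}

\subsection{Constructing the set}
Let $\B_j:=\{2,\ldots,j\}$ and $k_i:=2^ik_0(\B_2)$, where we take $k_0(\B_2)\in\N$. For $i\geq1$ let $j(i)$ be the largest $j\in[2,i+1]$ such that
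\begin{equation}\label{eq:slow}
k_0(\B_j)\leq k_i\qquad\text{and}\qquad C(\B_j)\leq C(\B_2)\,\omega(i).
\end{equation}
The value $j=2$ always qualifies, and every fixed $j$ qualifies for large $i$. Hence $j(i)\to\infty$.

Start with $\mathcal W_1:=\{[0,1)\}$ and $\ell_1:=1$. Given a family $\mathcal W_i$ of dyadic intervals of length $\ell_i$, apply Theorem~\ref{thm:balancing} to each $J\in\mathcal W_i$, with $\B=\B_{j(i)}$ and $k=k_i$. Let $\mathcal W_{i+1}$ be the union of the resulting libraries. Its intervals have a common length
\begin{equation}\label{eq:lengths}
\ell_{i+1}\leq2^{-2^{k_i}}\ell_i.
\end{equation}
Set $K:=\bigcap_i\bigcup\mathcal W_i$.

\subsection{Conclusion of the proof}
Fix $b\geq2$ and $x\in K$. Let $N$ be large, and let $i\geq2$ satisfy $\ell_i^{-1}\leq b^{N-1}<\ell_{i+1}^{-1}$. By \eqref{eq:lengths},
\[
i\leq k_i=2k_{i-1}\leq2\log_2(N\log_2b).
\]
In particular $i\leq N$ once $N$ is large in terms of $b$. Split $\{0,\ldots,N-1\}$ according to the stage $i'$ for which $\ell_{i'}^{-1}\leq b^n<\ell_{i'+1}^{-1}$. There are finitely many stages with $j(i')<b$, and they contain a number of indices that does not depend on $x$ or $N$. Part (a) and \eqref{eq:slow} apply to all the others. Since the $k_{i'}$ grow geometrically,
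\[
ND_N(x,b)\leq O_b(1)+C(\B_2)\,\omega(i)\sum_{i'\leq i}k_{i'}^{5/2}
=O_b\bigl(\omega(N)(\log N)^{5/2}\bigr).
\]
Enlarging the constant covers small $N$, and \eqref{eq:main} follows.

For the dimension, assign masses to dyadic intervals by $\nu([0,1)):=1$ and
\[
\nu(I):=\nu(J)\mu_J(I)\qquad(I\subset J\in\mathcal W_i,\ |I|\geq\ell_{i+1}),
\]
giving mass zero to all other dyadic intervals. If $\ell_{i+1}\leq|I|<\ell_i$, part (b) gives
\[
\nu(I)\leq3^i\,(|I|/\ell_i)^{1-1/k_i}\prod_{i'<i}(\ell_{i'+1}/\ell_{i'})^{1-1/k_{i'}}.
\]
As $k_i\to\infty$, and $3^i=\ell_i^{-o(1)}$ by \eqref{eq:lengths}, we get $\nu(I)=O_\varepsilon(|I|^{1-\varepsilon})$ for every $\varepsilon>0$. The masses therefore define a non-atomic Borel probability measure with $\nu(K)=1$, and the mass distribution principle gives $\dim_HK=1$.

For a fixed finite set $\B$, use $\B$ at every stage, with $k_i=2^i\lceil k_0(\B)\rceil$. The same argument gives \eqref{eq:main} for $b\in\B$ without $\omega$. \qed

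\begin{remark}\label{rem:computable}
The constants produced in Section~\ref{sec:balancing} are effective, and it is decidable whether all points of a given dyadic interval satisfy (a). Suppose $\omega$ is computable and integer valued. At each stage choose the leftmost subinterval of the required length that satisfies (a). By (b) it is not the only one, so its closure lies in its parent. The chosen intervals shrink to a computable number satisfying \eqref{eq:main}.
\end{remark}

\section{Word counts, non-resonance and balancing}\label{sec:balancing}

Throughout this section $k\in\N$ is fixed. Let $\mathcal S_b$ denote the $1$-periodic functions, scalar or vector valued, that are constant on each $b$-adic interval of length $b^{-k}$.

\subsection{Encoding orbits by vectors}

\begin{lemma}\label{lem:encoding}
For every $b\geq2$ there are a finite-dimensional Euclidean space $\mathcal E_b$ and an $\mathcal E_b$-valued function $\phi_b\in\mathcal S_b$ such that:
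\begin{enumerate}
\item[(i)] $\int_0^1\phi_b=0$, and $\int_0^1\phi_b(b^mx)\otimes\phi_b(b^nx)\,dx=0$ for distinct $m,n\geq0$.
\item[(ii)] $\bigl\|\sum_{n<p}\phi_b(b^nx)\bigr\|\leq10(p+k)$ for all $x$ and all $p\geq1$.
\item[(iii)] For each $y\in b^{-k}\Z\cap[0,1)$ there is $\alpha_y\in\mathcal E_b$ with $\|\alpha_y\|^2\leq6bk$ such that, for all $x$ and $p$,
\[
\Bigl|\sum_{n<p}\bigl(1_{[0,y)}(\{b^nx\})-y\bigr)-\Bigl\langle\alpha_y,\sum_{n<p}\phi_b(b^nx)\Bigr\rangle\Bigr|\leq15\sqrt b\,k.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The coordinates of $\mathcal E_b$ are indexed by the words $w$ over $\{0,\ldots,b-1\}$ of length $1\leq j\leq k$. Let $[w]$ be the $b$-adic interval coded by $w$. Call a word of length $j$ \emph{repetitive} if it has a period at most $j/3$, and put
\[
\lambda_w:=\begin{cases}1/\sqrt{jk}&\text{if $w$ is repetitive},\\ \sqrt{j/k}&\text{otherwise},\end{cases}
\qquad
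\Phi(x):=\Bigl(\sqrt{\lambda_w}\,\bigl(1_{[w]}(x)-b^{-|w|}\bigr)\Bigr)_w .
\]
Note that $\lambda_w\leq1$.

\medskip
\noindent\textbf{Step 1: orbit segments.}
Let $N(w)$ be the number of $n<p$ with $\{b^nx\}\in[w]$, so that $\sum_{|w|=j}N(w)=p$. Two occurrences of a non-repetitive word of length $j$ start more than $j/3$ places apart, so such a word has $N(w)\leq3p/j+1$. Using $N(w)\leq p$ for repetitive words,
\[
\sum_w\lambda_wN(w)^2\leq\sum_{j\leq k}\Bigl(\sqrt{j/k}\;p\Bigl(\frac{3p}{j}+1\Bigr)+\frac{p^2}{\sqrt{jk}}\Bigr)\leq8p^2+pk.
\]
Also $\sum_w\lambda_wb^{-2|w|}\leq1$. Therefore
\begin{equation}\label{eq:row}
\Bigl\|\sum_{n<p}\Phi(b^nx)\Bigr\|\leq\sqrt{8p^2+pk}+p\leq4(p+k).
\end{equation}

\medskip
\noindent\textbf{Step 2: intervals.}
Write $y=0.y_1\ldots y_k$ in base $b$. Then $[0,y)$ is the disjoint union of the intervals $[y_1\ldots y_{j-1}d]$ with $j\leq k$ and $d<y_j$. Let $\alpha_y$ have coordinate $\lambda_w^{-1/2}$ at these words and $0$ elsewhere, so that
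\begin{equation}\label{eq:pairing}
\ip{\alpha_y}{\Phi}=1_{[0,y)}-y.
\end{equation}
Let $\mathcal C$ be the set of $j\leq k$ such that $y_1\ldots y_{j-1}d$ is repetitive for some $d\neq y_j$. We claim that $j'\geq2j$ whenever $j<j'$ both lie in $\mathcal C$. The argument is a case of the Fine--Wilf periodicity lemma.

Let $q\leq j/3$ and $q'\leq j'/3$ be the corresponding periods. Then $y_i=y_{i-q}$ for $q<i<j$, while $y_j\neq y_{j-q}$. Also $y_i=y_{i-q'}$ for $q'<i<j'$. If $q+q'<j$, these relations give
\[
y_j=y_{j-q'}=y_{j-q'-q}=y_{j-q},
\]
a contradiction. So $q'\geq2j/3$ and $j'\geq3q'\geq2j$, as claimed. It follows that
\[
\|\alpha_y\|^2\leq b\sum_{j\leq k}\sqrt{k/j}+b\sum_{j\in\mathcal C}\sqrt{jk}\leq2bk+bk\sum_{i\geq0}2^{-i/2}\leq6bk.
\]

\medskip
\noindent\textbf{Step 3: removing a coboundary.}
Let $\mathcal Lf(x):=b^{-1}\sum_{d<b}f((x+d)/b)$ for $x\in[0,1)$. If $|w|=j$, then $\mathcal L^i1_{[w]}$ equals $b^{-i}1_{[w_{i+1}\ldots w_j]}$ for $i<j$, and equals the constant $b^{-j}$ for $i\geq j$. Thus the words of length $j$ contribute at most $b^{-i}$ to $\|\mathcal L^i\Phi(x)\|^2$ if $i<j$, and nothing otherwise. Hence the finite sum $\psi:=\sum_{i\geq1}\mathcal L^i\Phi$ satisfies $\|\psi(x)\|\leq3\sqrt k$, and it depends only on the first $k-1$ digits of $x$. Define
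\[
\phi_b(x):=\Phi(x)+\psi(x)-\psi(bx).
\]
Then $\phi_b\in\mathcal S_b$ and $\mathcal L\phi_b=\mathcal L\Phi+\mathcal L\psi-\psi=0$. Since $\mathcal L$ is the adjoint of composition with $x\mapsto bx$, this gives (i). The sums of $\phi_b$ and of $\Phi$ along an orbit segment differ by a vector of norm at most $6\sqrt k$. So (ii) follows from \eqref{eq:row}, and (iii) follows from \eqref{eq:pairing}.
\end{proof}

\subsection{Non-resonant windows}\label{subsec:windows}
Let $\B$ consist of $r$ pairwise multiplicatively independent bases, all at most $2^\beta$, where $\beta\in\N$. Put
\[
H:=2^{\beta k},\qquad P:=H^{20},\qquad L:=42\beta^2r,\qquad Q:=H^L.
\]
Thus $b^k\leq H$ for $b\in\B$, and $P^2\leq Q$. From now on, implied constants depend only on $\B$.

\begin{lemma}\label{lem:windows}
Let $a\in\B$ and $R\geq1$. There is a set $\mathcal M$ of $k$ consecutive integers $m$, each with $RQ^5\leq a^m\leq RQ^6$, such that
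\[
\bigl|\E_I\bigl[f(a^mx)g(b^nx)\bigr]\bigr|\lesssim H^{-9}\|f\|_\infty\|g\|_\infty
\]
whenever $m\in\mathcal M$, $b\in\B\setminus\{a\}$, $b^n\geq R$, $|I|=1/R$, and $f\in\mathcal S_a$, $g\in\mathcal S_b$ are scalar functions of mean zero.
\end{lemma}

\begin{proof}
Consider the integers $m$ with $RQ^5\leq a^m\leq RQ^6$. There are at least $Lk$ of them. Call such an $m$ \emph{$b$-resonant} if
\[
|ha^m-h'b^n|<RQ\qquad\text{for some }n\geq0\text{ and integers }0<|h|,|h'|\leq P.
\]
In that case we may take $h,h'>0$, and then $|h'b^n/(ha^m)-1|<Q^{-4}$.

Suppose $m_1<m_2$ are both $b$-resonant, with data $(h_i,h_i',n_i)$. Put $d:=m_2-m_1$ and $d':=n_2-n_1$, so that $a^d\leq Q$. The rational number
\[
\varrho:=\frac{h_1h_2'\,b^{d'}}{h_2h_1'\,a^d}
\]
satisfies $|\varrho-1|\leq3Q^{-4}$. If $d'<0$, this forces $b^{-d'}\leq2P^2$. So in all cases the denominator of $\varrho$ is at most $2P^4Q\leq2Q^3$. Hence $\varrho=1$.

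Consequently, for every prime $p$, the valuation $e_p:=d'v_p(b)-dv_p(a)$ has absolute value at most $2\log_2P=40\beta k$. By multiplicative independence there are distinct primes $p,q$ with $v_p(b)v_q(a)\neq v_q(b)v_p(a)$. Then $v_q(b)e_p-v_p(b)e_q$ is a non-zero multiple of $d$, so
\[
d\leq\bigl(v_p(b)+v_q(b)\bigr)\,40\beta k\leq40\beta^2k.
\]
Thus the $b$-resonant integers lie in a block of at most $41\beta^2k$ consecutive integers. Delete such a block for each of the $r-1$ bases $b\neq a$. At least $rk$ integers remain, in at most $r$ runs. Choose $\mathcal M$ inside a longest run.

Now assume $\|f\|_\infty=\|g\|_\infty=1$, and let $f_P,g_P$ be the Fourier partial sums of degree $P$. The function $f$ has at most $H$ jumps on the circle, so $|\widehat f(h)|\leq H/|h|$ and $\|f-f_P\|_2\lesssim H^{-9}$. The same holds for $g$. By Lemma~\ref{lem:periodic} and Cauchy--Schwarz, replacing $f,g$ by $f_P,g_P$ changes the average by $O(H^{-9})$. Every frequency $\xi$ of $f_P(a^mx)g_P(b^nx)$ has $|\xi|\geq RQ$, so $|\E_Ie^{2\pi i\xi x}|\leq1/Q$. The coefficients of each of $f_P,g_P$ have $\ell^1$ norm at most $\sqrt{2P}$. The remaining average is therefore at most $2P/Q\lesssim H^{-9}$.
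\end{proof}

\subsection{Proof of the balancing theorem}

\begin{proof}[Proof of Theorem~\ref{thm:balancing}]
We first reduce to independent bases. Each multiplicative dependence class in $\B$ has a common power $c$. Let $c=b^q$. Up to $2q$ elements, a set $\mathcal I$ as in (a) is a union of blocks $\{qn,\ldots,qn+q-1\}$, with $n$ ranging over a set $\mathcal I'$ that is admissible in (a) for the base $c$. The preimage of an interval under $y\mapsto\{b^iy\}$ consists of $b^i$ intervals, so
\[
\Delta_b(x;\mathcal I)\leq2q+\sum_{i<q}b^i\,\Delta_c(x;\mathcal I').
\]
We may thus assume that $\B$ is as in Section~\ref{subsec:windows}, and we take $k$ large in terms of $\B$. The rest of the proof has five steps.

\medskip
\noindent\textbf{Step 1: rounds and error vectors.}
Put
\[
T:=2^k\leq H,\qquad R_s:=Q^{4s}/|J|,\qquad\delta:=Q^{-4(2T+1)}\leq2^{-2^k}.
\]
An \emph{$s$-cell} is a dyadic subinterval of $J$ of length $1/R_s$. Let $\F_s$ be the algebra generated by the $s$-cells, and let $\E_s$ be conditional expectation on $\F_s$ for Lebesgue measure.

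For $1\leq t\leq T$ and $b\in\B$, let
\[
\mathcal N_t^b:=\{n:R_{2t-2}Q^2\leq b^n<R_{2t}Q^2\}.
\]
This set has $O(k)$ elements. It contains the window $\mathcal M_t^b$ given by Lemma~\ref{lem:windows} for the base $b$ and $R=R_{2t-2}$, whose elements satisfy $R_{2t-1}Q\leq b^m\leq R_{2t-1}Q^2$. Define
\[
F_t^b(x):=\sum_{n\in\mathcal N_t^b}\phi_b(b^nx),\qquad
W_t^b(x):=\sum_{m\in\mathcal M_t^b}\phi_b(b^mx),\qquad
V_t^b:=\E_{2t+1}F_t^b.
\]
Consecutive rounds share some digits, so we accumulate even and odd rounds separately:
\[
X_t^b:=0\quad(t\leq0),\qquad X_t^b:=X_{t-2}^b+V_t^b\quad(t\geq1).
\]
Then $X_{t-2}^b$ is $\F_{2t-2}$-measurable. By Lemma~\ref{lem:encoding}(ii),
\begin{equation}\label{eq:sizes}
\|F_t^b\|,\ \|V_t^b\|\lesssim k,\qquad\|W_t^b\|\leq20k,\qquad\|X_t^b\|\lesssim kH.
\end{equation}
All values of $W_t^b$ lie in the set $\mathcal V_b$ of values of $y\mapsto\sum_{n<k}\phi_b(b^ny)$. That function depends on fewer than $2k$ digits, so $|\mathcal V_b|\leq H^2$.

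Let $\Gamma_b:=\int_0^1\phi_b\otimes\phi_b$, a positive semidefinite operator on $\mathcal E_b$. By Lemma~\ref{lem:encoding}(i),
\begin{equation}\label{eq:cov}
\int_0^1W_t^b\otimes F_t^b=\int_0^1W_t^b\otimes W_t^b=k\Gamma_b,\qquad
\int_0^1F_t^b\otimes F_t^b=|\mathcal N_t^b|\,\Gamma_b.
\end{equation}

\medskip
\noindent\textbf{Step 2: the biased measure.}
Let $A\geq400$ be a constant, to be fixed in Step~4, and put $\kappa:=1/(Ak^3)$. Call round $t$ \emph{active} at $x$ if
\begin{equation}\label{eq:active}
\kappa\,|\ip{X_{t-2}^a(x)}{w}|\leq\frac1{4r}\qquad\text{for all }a\in\B,\ w\in\mathcal V_a.
\end{equation}
This condition is $\F_{2t-2}$-measurable. Set
\[
G_t:=-\kappa\sum_{a\in\B}\ip{X_{t-2}^a}{W_t^a}
\]
where round $t$ is active, and $G_t:=0$ elsewhere. Then $|G_t|\leq1/4$. The function
\[
\rho_t:=1+\E_{2t}G_t-\E_{2t-1}G_t
\]
is $\F_{2t}$-measurable, takes values in $[1/2,3/2]$, and has $\E_{2t-1}\rho_t=1$. Hence
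\[
d\mu:=|J|^{-1}\rho_1\cdots\rho_T\,dx
\]
is a probability measure on $J$. For every $\F_{2t+1}$-measurable $Z$,
\begin{equation}\label{eq:cond}
\E^\mu[Z\mid\F_{2t-2}]=\E_{2t-2}[\rho_tZ].
\end{equation}

\medskip
\noindent\textbf{Step 3: the drift.}
We claim that, wherever round $t$ is active,
\begin{equation}\label{eq:drift}
\bigl\|\E^\mu[V_t^b\mid\F_{2t-2}]+\kappa k\Gamma_bX_{t-2}^b\bigr\|\leq H^{-2}.
\end{equation}
Fix a $(2t-2)$-cell $I$ on which the round is active. The vectors $X_{t-2}^a$ are constant on $I$. By \eqref{eq:cond}, and because $\rho_t$ is $\F_{2t+1}$-measurable, the conditional expectation in \eqref{eq:drift} equals $\E_I[\rho_tF_t^b]$.

We first compare $\rho_t$ with $1+G_t$. Each $W_t^a$ has mean zero and a period at most $1/(R_{2t-1}Q)$. So Lemma~\ref{lem:periodic} and \eqref{eq:active} give $|\E_{2t-1}G_t|\leq1/Q$ on $I$. Next, $W_t^a$ is constant between consecutive points of $q^{-1}\Z$, for an integer $q$ with $R_{2t-2}\leq q\leq R_{2t-1}Q^2H$. The $2t$-cells on which it is not constant therefore occupy a fraction at most $2q/R_{2t}\leq2H/Q^2$ of $I$. Consequently
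\[
\E_I|\rho_t-1-G_t|\lesssim1/Q.
\]

The functions $F_t^b$ and $W_t^b$ have a common period at most $|I|Q^{-2}$. For a unit vector $\theta\in\mathcal E_b$, Lemma~\ref{lem:periodic}, \eqref{eq:sizes} and \eqref{eq:cov} give
\begin{align*}
\E_I\ip{\theta}{F_t^b}&=O(kQ^{-2}),\\
\E_I\bigl[\ip{X_{t-2}^b}{W_t^b}\ip{\theta}{F_t^b}\bigr]&=k\ip{\theta}{\Gamma_bX_{t-2}^b}+O(k^3HQ^{-2}).
\end{align*}
For $a\neq b$, apply Lemma~\ref{lem:windows} with $f=\ip{X_{t-2}^a}{\phi_a}$ and $g=\ip{\theta}{\phi_b}$. These have supremum norms $O(k^2H)$ and $O(k)$, and there are $O(k^2)$ pairs $(m,n)$. Thus
\[
\E_I\bigl[\ip{X_{t-2}^a}{W_t^a}\ip{\theta}{F_t^b}\bigr]=O(k^5H^{-8}).
\]
Since $\kappa\leq1$ and $\theta$ is arbitrary, adding these estimates proves \eqref{eq:drift} for large $k$.

\medskip
\noindent\textbf{Step 4: concentration.}
Put $S_b:=\mathrm{Id}-\kappa k\Gamma_b$. By \eqref{eq:sizes} and \eqref{eq:cov}, $k\Gamma_b\leq400k^2\,\mathrm{Id}$, so $S_b$ is symmetric with spectrum in $[0,1]$. Define
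\[
\xi_t^b:=V_t^b-\E^\mu[V_t^b\mid\F_{2t-2}],\qquad
Y_t^b:=\sum_{0\leq j<t/2}S_b^{\,j}\,\xi_{t-2j}^b.
\]
The vector $\xi_{t-2}^b$ is $\F_{2t-2}$-measurable. So, along either parity of $t$, the $\xi_t^b$ are martingale differences under $\mu$. This holds whether or not the rounds are active. For every $\theta\in\mathcal E_b$, by \eqref{eq:cond}, Jensen's inequality, Lemma~\ref{lem:periodic} and \eqref{eq:cov},
\[
\E^\mu\bigl[\ip{\theta}{\xi_t^b}^2\mid\F_{2t-2}\bigr]\leq\tfrac32\,\E_{2t-2}\ip{\theta}{F_t^b}^2\leq3|\mathcal N_t^b|\ip{\theta}{\Gamma_b\theta}.
\]
Hence there is a constant $C_0\geq1$, depending only on $\B$ and not on $A$, with
\[
\|\xi_t^b\|\leq C_0k,\qquad
\E^\mu\bigl[\ip{\theta}{\xi_t^b}^2\mid\F_{2t-2}\bigr]\leq C_0k\ip{\theta}{\Gamma_b\theta}.
\]

Fix $t$ and a unit vector $\theta$. The sum $\ip{\theta}{Y_t^b}=\sum_j\ip{S_b^{\,j}\theta}{\xi_{t-2j}^b}$, read in order of increasing time, is a martingale with increments at most $C_0k$. Its conditional variances sum to at most
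\[
C_0k\sum_{j\geq0}\ip{S_b^{\,j}\theta}{\Gamma_bS_b^{\,j}\theta}
=\frac{C_0}{\kappa}\sum_{j\geq0}\ip{\theta}{(\mathrm{Id}-S_b)S_b^{\,2j}\theta}
\leq\frac{C_0}{\kappa}=C_0Ak^3.
\]
Now set
\[
\varepsilon:=\frac1{200r},\qquad A:=\frac{18C_0\beta}{\varepsilon^2},\qquad u:=\varepsilon Ak^2.
\]
Theorem~\ref{thm:freedman} gives
\begin{equation}\label{eq:tail}
\mu\bigl(|\ip{\theta}{Y_t^b}|\geq u\bigr)\leq2\exp\Bigl(-\frac{\varepsilon^2Ak}{3C_0}\Bigr)\leq2H^{-6}.
\end{equation}

\medskip
\noindent\textbf{Step 5: pruning.}
Let $\Theta_b$ consist of $\mathcal V_b$ together with the vectors $\alpha_y$ of Lemma~\ref{lem:encoding}, so that $|\Theta_b|\leq2H^2$. Let $\Omega$ be the set of $x\in J$ such that, for all $b\in\B$ and $1\leq t\leq T$:
\begin{enumerate}
\item $|\ip{\theta}{Y_t^b(x)}|\leq u\|\theta\|$ for every $\theta\in\Theta_b$;
\item $F_t^b$ is constant on the $(2t+1)$-cell containing $x$.
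\end{enumerate}
By \eqref{eq:tail} and a union bound, (1) fails with probability at most $4rH^{-3}$. The function $F_t^b$ is constant between consecutive points of $q^{-1}\Z$, for an integer $q$ with $R_{2t-2}\leq q\leq R_{2t}Q^2H$. So for given $b$ and $t$, condition (2) fails on a fraction at most $2H/Q^2$ of each $(2t-2)$-cell. By \eqref{eq:cond}, its total failure probability is at most $3rH^2/Q^2$. Hence $\mu(\Omega)\geq1/2$ for large $k$.

The set $\Omega$ is a union of $(2T+1)$-cells, which have length $\delta|J|$. Let $\mathcal W$ be the family of these cells, and let $\mu_J$ be $\mu$ conditioned on $\Omega$.

Fix $x\in\Omega$. We show by induction on $t$ that round $t$ is active at $x$ and that
\begin{equation}\label{eq:state}
|\ip{\theta}{X_t^b(x)}|\leq2u\|\theta\|\qquad(b\in\B,\ \theta\in\Theta_b).
\end{equation}
The inequality is trivial for $t\leq0$. If it holds for $t-2$, then for $a\in\B$ and $w\in\mathcal V_a$,
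\[
\kappa\,|\ip{X_{t-2}^a(x)}{w}|\leq\kappa\cdot2u\cdot20k=40\varepsilon<\frac1{4r},
\]
so round $t$ is active. By \eqref{eq:drift}, for $s=t,t-2,\ldots$ with $s\geq1$ we then have
\[
\|X_s^b-S_bX_{s-2}^b-\xi_s^b\|\leq H^{-2}\quad\text{at }x.
\]
Iterating, and using $\|S_b\|\leq1$, gives $\|X_t^b(x)-Y_t^b(x)\|\leq TH^{-2}\leq u$. Together with (1), this proves \eqref{eq:state}.

We can now verify (a). By (2),
\[
X_t^b(x)+X_{t-1}^b(x)=\sum_{n\in\mathcal I_t}\phi_b(b^nx),\qquad\text{where }\mathcal I_t:=\mathcal N_1^b\cup\cdots\cup\mathcal N_t^b.
\]
So \eqref{eq:state} and Lemma~\ref{lem:encoding}(iii) give, for every $y\in b^{-k}\Z\cap[0,1)$,
\[
\Bigl|\sum_{n\in\mathcal I_t}\bigl(1_{[0,y)}(\{b^nx\})-y\bigr)\Bigr|\leq4u\sqrt{6bk}+15\sqrt b\,k\lesssim k^{5/2}.
\]
The same bound is trivial for $y=1$. By monotonicity in $y$, passing to an arbitrary $y\in[0,1]$ costs at most $|\mathcal I_t|\,b^{-k}\lesssim k$. Thus $\Delta_b(x;\mathcal I_t)\lesssim k^{5/2}$. Every set $\mathcal I$ as in (a) agrees, up to $O(k)$ elements, with $\mathcal I_t\setminus\mathcal I_{t'}$ for some $0\leq t'\leq t\leq T$, where $\mathcal I_0=\varnothing$. This proves (a).

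For (b), let $I\subsetneq J$ be dyadic with $|I|\geq\delta|J|$; the case $I=J$ is trivial. Let $t\leq T$ be the largest integer with $|I|<1/R_{2t-2}$. Then $I\in\F_{2t+1}$, so $\mu(I)\leq(3/2)^t|I|/|J|$. Moreover $|J|/|I|>Q^{8(t-1)}\geq2^{k(t-1)}$, and hence $(3/2)^{t-1}\leq(|J|/|I|)^{1/k}$. Therefore
\[
\mu_J(I)\leq2\mu(I)\leq3\,(|I|/|J|)^{1-1/k},
\]
which is (b).
\end{proof}

\end{document}
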